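# Arnold diffusion in every direction, up to an exponentially small error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider time-periodic perturbations $H_0(p)+\epsilon H_1(\theta,p,t)$ of a strictly convex integrable system with $n\ge2$ degrees of freedom. For $n=2$ and fixed $\rho>0$, Kaloshin and Zhang proved that $\rho$-dense orbits exist generically in a cusp: the direction $H_1$ must be generic, and $\epsilon$ must be small depending on $H_1$. We prove a result that is uniform on a full ball and in which $\rho$ tends to zero. For every $H_1$ and every small $\epsilon$, there is an open set of perturbations with an $\epsilon^{1/2-\kappa}$-dense orbit at distance $O(\epsilon^N)$ from $\epsilon H_1$. Here $\kappa>0$ and $N$ are arbitrary, and $H_1$ is sufficiently smooth. For analytic data the distance is exponentially small. The proof is variational and does not use normally hyperbolic cylinders.

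## 1 Introduction

The quasi-ergodic hypothesis predicts that a typical Hamiltonian system has a dense orbit. Near an integrable system most orbits lie on KAM tori, so a dense orbit would have to travel through the resonant gaps between them. Arnold [Ar] showed by an example that such travel is possible, and conjectured that it is typical.

For convex systems the conjecture is known in the form proposed by Mather [Ma3], in which the perturbation belongs to a cusp. These results do not apply to a perturbation whose direction is degenerate, or is too close to a degenerate one in comparison with its size. In this paper we treat all perturbations in a ball.

### 1.1 Statement of the result

Let $n\ge2$, $\mathbb T=\mathbb R/\mathbb Z$, and $X=\mathbb T^n\times\mathbb T$, with points $x=(\theta,t)$. Let $B\subset\mathbb R^n$ be the closed unit ball. We assume that $H_0:\mathbb R^n\to\mathbb R$ is smooth, that
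$$D^{-1}I\le \partial^2H_0\le DI,$$
and that its higher derivatives are bounded. Norms of perturbations are taken on $X\times\mathbb R^n$.

**Theorem 1.1.** *Let $r\ge2$ and $N\geq 1$ be integers, and let $0<\kappa<1/2$. There are $m$ and $\epsilon_0>0$, depending only on $H_0,r,N,\kappa$, with the following property. Suppose that*

- *$\|H_1\|_{C^m}\le1$ and $0<\epsilon<\epsilon_0$;*
- *$U_1,\dots,U_l$ are open sets, each containing a ball of radius $\epsilon^{1/2-\kappa}$ centered in $X\times B$.*

*Then the ball*
$$\{P:\ \|P-\epsilon H_1\|_{C^r}<\epsilon^N\}$$
*contains a nonempty open set of perturbations $P$ for which $H_0+P$ has an orbit visiting $U_1,\dots,U_l$ in this order.*

*Suppose in addition that $\partial^2H_0$ is bounded and holomorphic for $|\mathrm{Im}\,p|<s_0$, and that $H_1$ is holomorphic and bounded by $1$ for $|\mathrm{Im}\,x|,|\mathrm{Im}\,p|<s_0$. Then, for $\epsilon<\epsilon_0(H_0,r,\kappa,s_0)$, the radius $\epsilon^N$ can be replaced by $\exp(-\epsilon^{-a})$, where $a=\kappa/(40n+80)$.*

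The threshold $\epsilon_0$ does not depend on $H_1$, on $l$, or on the sets $U_i$. Applying the theorem with $\kappa/2$ to a finite cover of $X\times B$, we obtain:

**Theorem 1.2 (Almost density).** *For every $\|H_1\|_{C^m}\le 1$ and every $0<\epsilon<\epsilon_0$, the $C^r$ ball of radius $\epsilon^N$ about $\epsilon H_1$ contains a nonempty open set of perturbations with an orbit whose $\epsilon^{1/2-\kappa}$-neighborhood contains $X\times B$. In the analytic case the radius can be taken exponentially small in a power of $1/\epsilon$.*

### 1.2 Discussion of the result

**Relation with the theorem of Kaloshin and Zhang.** Fix nonempty open sets $U_1,\dots,U_l\subset B$. Let $\mathcal W$ be the open set of all perturbations with an orbit whose action visits them in order. Theorem 1.1 of [KZ] says that, for $n=2$ and $5\le r<\infty$, the set $\mathcal W$ is dense in a cusp
$$\{\epsilon H_1:\ H_1\in\mathcal U,\ 0<\epsilon<\epsilon_0(H_1)\},$$
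where $\mathcal U$ is open and dense in the unit sphere of $C^r$. For the other perturbations, a compactness argument based on that theorem gives only $\mathrm{dist}_{C^r}(P,\mathcal W)=o(\|P\|_{C^m})$ for $m>r$, with no rate. Our theorem gives, for every $n\ge 2$,
$$\mathrm{dist}_{C^r}(P,\mathcal W)\le\|P\|_{C^m}^N\qquad\text{for all nonzero }P\text{ in a ball of }C^m. \tag{1.1}$$
It also replaces the fixed scale $\rho$ of the Almost Density Theorem of [KZ] by $\epsilon^{1/2-\kappa}$. Up to $\kappa$, this is the width of a strong resonance.

**Other results.** Cusp-generic diffusion for three degrees of freedom is also the subject of [Ch] and [Mar]. Arbitrary dimension is treated in [BKZ] along one resonance, and in [CX] globally. Gulkanov [Gu] treats autonomous analytic systems without convexity, for a generic integrable part, a residual set of directions and every sufficiently small $\epsilon$. In these works the direction is generic, the threshold depends on it, and the target sets are fixed before $\epsilon$. Special perturbations of an integrable system whose orbits fill large sets are constructed in [KZZ] and [GK].

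**What is not proved.** One would like to replace the right-hand side of (1.1) by zero, so that diffusion is open and dense in a ball. We do not prove this, and we do not reprove the density on the cusp obtained in [KZ]. Our error is the remainder of a resonant normal form. This remainder creates stochastic layers, and we do not know how to cross their boundaries using a perturbation smaller than the remainder itself. We give no estimate for the diffusion time or for the size of the open set.

**Sources of the method.** We use Mather's variational method [Ma1, Ma2] and a closed version of Bernard's forcing relation [Be2]. Several other ideas are borrowed:

- The choice of minimizing sets by a potential that vanishes on them goes back to Mañé [Mn].
- Genericity of the Arnold mechanism on cylinders is due to Cheng and Yan [CY]. In place of their Hölder estimates we use a convexity argument in the spirit of [BC].
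- Averaging with a cutoff of the small divisors is used in [BKZ].
- Resonances of very different orders are used in [KZ2] and [CX]. A smallness condition on the coupling of two resonances, similar to (4.2) below, appears in [Gu].

### 1.3 Scheme of diffusion

We first remove the remainder of a normal form. Away from multiple resonances, the resulting system depends locally on a single combination of angles, so its invariant tori and separatrices are explicit.

We then choose a polygonal path of resonant frequencies, and on each torus of the path we select one invariant subtorus. The path leaves each separatrix in a direction for which the limits of these subtori miss a hypersurface of $X$. A small perturbation vanishing on the selected sets confines the Mañé sets to them. Finally, a random potential produces connecting orbits along the whole path.

Section 2 reduces Theorem 1.1 to three propositions, which are proved in Sections 3–6.

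## 2 Reduction of the main theorem

### 2.1 Weak KAM theory

A *Tonelli Hamiltonian* here is a smooth function on $X\times\mathbb R^n$ with $\partial_p^2H$ bounded and uniformly positive, and with $\partial_xH$ bounded. Let $L$ be its Lagrangian and $\alpha$ Mather's convex function. We identify a curve $\gamma$ with its graph in $X$. For $c\in\mathbb R^n$ put
$$A_c(\gamma)=\int\big(L-c\cdot\dot\gamma+\alpha(c)\big)\,dt.$$
Let $\Pi_c(x,y)$ be the infimum of $A_c$ over curves from $x$ to $y$.

A function $u$ on $X$ is *dominated* if the *defect*
$$d_u(\gamma)=A_c(\gamma)-u(\text{end})+u(\text{start})$$
is nonnegative for every curve. A curve of zero defect is *calibrated*. A backward (forward) *weak KAM solution* is a dominated function such that every point is the end (start) of a calibrated half-infinite curve, called a *ray*.

The Mañé set $\widetilde{\mathcal N}(c)$ is the union of the complete orbits that realize $\Pi_c$ on every segment. It contains the Aubry set $\widetilde{\mathcal A}(c)$, which contains the Mather set $\widetilde{\mathcal M}(c)$. We omit the tilde for projections to $X$. We use the following standard facts [Ma1, Ma2, Be1, Be2, CIS]; see also [KZ, §§6–7].

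**(W1)** Weak KAM solutions are Lipschitz, locally uniformly in $(H,c)$, and limits of solutions are solutions. Rays are orbits asymptotic to the Aubry set. At an interior point of a ray the solution is differentiable, with differential $(p-c,\alpha(c)-H)$.

**(W2)** The Aubry set is a graph over its projection, and its orbits are calibrated by every dominated function. The Mañé set is compact and upper semicontinuous in $(H,c)$.

**(W3)** A backward solution is determined by its values on $\mathcal M(c)$. If it is unique up to a constant, then $\widetilde{\mathcal N}(c)=\widetilde{\mathcal A}(c)$.

**(W4)** Suppose that the minimizing measure is unique, and let $\zeta\in\mathcal M(c)$. Then $u^-=\Pi_c(\zeta,\cdot)$ and $u^+=-\Pi_c(\cdot,\zeta)$ are the only backward and forward solutions, up to constants. The minimal actions $A_c^S(x,y)$ over curves of duration $S\geq 1$ are equi-Lipschitz in the space variables, and
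$$\liminf_{S\to\infty}A_c^S(x,y)=u^-(y)-u^+(x).$$

**Lemma 2.1.** *Let $w\in C^1(X)$ satisfy $\partial_tw+H(x,c+\partial_\theta w)\le E$. Let $Y$ be the subset of the graph $p=c+\partial_\theta w$ on which equality holds, and let $Y_0$ be the union of the supports of the invariant probability measures carried by $Y$. If $Y_0\ne\emptyset$, then $\alpha(c)=E$. If moreover any two points of $Y_0$ are joined by a Lipschitz arc in $Y_0$, then $\widetilde{\mathcal N}(c)\subset Y$.*

*Proof.* We have $L-c\cdot\dot\gamma+E\ge\frac{d}{dt}w(\gamma)$, with equality exactly at the points corresponding to $Y$. Hence $\alpha(c)=E$, the function $w$ is dominated, $\widetilde{\mathcal A}(c)\subset Y$, and $\widetilde{\mathcal M}(c)=Y_0$. By (W1), every backward solution has the same differential as $w$ on $\mathcal M(c)$. It therefore differs from $w$ by a constant there, and (W3) applies. ∎

### 2.2 Sufficient condition for Arnold diffusion

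A class $c$ is **thin** if there is a continuous map $X\to\mathbb T$, not homotopic to a constant, which omits a value on $\mathcal N(c)$. By (W2), this is an open condition on $(H,c)$.

**Proposition 2.2** (Section 6). *Let $H$ be Tonelli, and let $c_1,\dots,c_l$ lie in one connected component of its set of thin classes. Let $O_i$ be open sets such that every orbit in $\widetilde{\mathcal N}(c_i)$ meets $O_i$. Then there are arbitrarily $C^r$-small smooth potentials $V(x)$ for which $H-V$ has an orbit visiting $O_1,\dots,O_l$ in order.*

### 2.3 Normal form and diffusion path

For $k=(\vec k,k_0)\in\mathbb Z^n\times\mathbb Z$ with $\vec k\neq0$, let
$$S_k=\{\omega\in\mathbb R^n:\ k\cdot(\omega,1)=0\}.$$
Put
$$\rho=\epsilon^{1/2-\kappa},\qquad \delta=\epsilon^{1/2-\kappa/2},\qquad K_0=\lfloor\epsilon^{-2a}\rfloor,\qquad K=K_0^2.$$
The hyperplanes $S_k$ with $|k|\le K$ are called *strong*. Throughout, $\epsilon$ is small.

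A **normal form** is a smooth function $Z=\sum Z_k(p)e^{2\pi ik\cdot x}$ with bounded derivatives, satisfying $|Z|\le C\epsilon$ and $|\partial_p^2Z|\le C\epsilon^{\kappa/2}$, and such that for $k\neq0$
$$Z_k(p)\ne0\quad\Longrightarrow\quad \vec k\ne0,\quad |k|\le K,\quad \mathrm{dist}(\nabla H_0(p),S_k)\le\delta. \tag{2.1}$$

**Proposition 2.3** (Section 3). *There are a Hamiltonian $H_*$, a normal form $Z$ and a diffeomorphism $\Phi$ of $X\times\mathbb R^n$ such that:*

1. *$\|H_*-H_0-\epsilon H_1\|_{C^r}$ is less than half of the radius in Theorem 1.1.*
2. *$\Phi$ is isotopic to the identity, moves $p$ by at most $\delta$, and has bounded derivatives up to order $r$.*
3. *For every $Q$, the map $\Phi$ sends orbits of $H_*+Q\circ\Phi$ to orbits of $H_0+Z+Q$.*

Let $\Omega$ be the open set of frequencies that are within distance $3\delta$ of at most one strong hyperplane.

**Proposition 2.4** (Section 5). *Let $Z$ be a normal form. Let $\omega_1,\dots,\omega_l$ lie in one component of $\Omega$ and belong to no $S_k$. Let $O_i$ be an open set that meets every continuous graph over $X$ contained in $\{|\nabla H_0(p)-\omega_i|\le\delta\}$. Then there are arbitrarily $C^r$-small smooth compactly supported functions $Q$ such that $H_0+Z+Q$ satisfies the hypotheses of Proposition 2.2 for suitable classes $c_i$.*

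**Lemma 2.5.** *One component of $\Omega$ meets every ball of radius $\rho/(2D)$.*

*Proof.* Distinct parallel strong hyperplanes are at distance at least $K^{-2}>6\delta$. Nonparallel ones make an angle at least $K^{-2}$. So the complement of $\Omega$ is covered by $CK^{2n+2}$ tubes of radius $\lambda=C\delta K^2$ around affine subspaces of codimension two.

Tile $\mathbb R^n$ by cubes of side $\rho/(4D\sqrt n)$, and choose independent uniform points in two adjacent cubes. Any fixed convex combination of these points has density at most $C\rho^{-n}$ and lies in a box of size $C\rho$. It is therefore within $2\lambda$ of a given subspace with probability at most $C(\lambda/\rho)^2$. Testing $C\rho/\lambda$ points of the segment joining the two points, we see that the segment leaves $\Omega$ with probability at most
$$CK^{2n+4}\delta/\rho\le C\epsilon^{3\kappa/10}<1/10.$$
By Fubini's theorem, each cube has at least $9/10$ of its volume in one component of $\Omega$. This component is the same for adjacent cubes. ∎

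*Proof of Theorem 1.1.* Let $(x_i,p_i)$ be the center of the ball contained in $U_i$. By Lemma 2.5, choose nonresonant frequencies $\omega_i$ in one component of $\Omega$, with $|\omega_i-\nabla H_0(p_i)|<\rho/(2D)$.

Take a graph contained in $\{|\nabla H_0(p)-\omega_i|\le\delta\}$. Its preimage under $\Phi$ projects onto $X$, since the projection has degree one. This preimage lies in
$$|p-p_i|\le\rho/2+(D+1)\delta<\rho,$$
so it meets $U_i$. Thus Propositions 2.4 and 2.2 apply to $O_i=\Phi(U_i)$.

They give an orbit of $H_*+(Q-V)\circ\Phi$ visiting $U_1,\dots,U_l$ in order, with $(Q-V)\circ\Phi$ arbitrarily small in $C^r$. The existence of such an orbit is a $C^2$-open property. ∎

## 3 The normal form

We prove Proposition 2.3 by Moser's path method.

In the smooth case, fix an integer $J$ with $\kappa J/2\ge N+r+1$. In the analytic case, take $J=K_0$. Put
$$J'=J+r+1,\qquad \sigma=\frac{\delta}{KJ'}.$$
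In this section constants are independent of $\epsilon$ and $H_1$.

Let $P$ be the Fourier truncation of $\epsilon H_1$ to $|k|\le K_0$. In the smooth case we first mollify $H_1$, with an arbitrarily small $C^r$ error. The truncation error in $C^r$ is $O(\epsilon^{N+1})$ if $m$ is large, and it is $O(e^{-K_0/C})$ in the analytic case.

We use the submultiplicative norms
$$\|f\|_j=\sum_k\sup_p\sum_{|\beta|\le j}\frac{\sigma^{|\beta|}}{\beta!}|\partial_p^\beta f_k(p)|.$$
Then $\|P\|_{J'}\le C\epsilon$. This follows from $m\ge J'+n+2$ in the smooth case, and from Cauchy's estimates in the analytic case. For trigonometric polynomials of degree at most $K$, and for $j\le J'$,
$$\|\{f,g\}\|_{j-1}\le CKJ'\sigma^{-1}\|f\|_j\|g\|_j. \tag{3.1}$$

Choose an even smooth function $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$, with $|\chi^{(j)}|\le(CJ')^j$ for $j\le J'$. It can be obtained by convolving an indicator function with $J'$ bump functions of width comparable to $1/J'$. The function $(1-\chi(\xi))/\xi$ satisfies bounds of the same form.

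Let $\nu_k(p)=k\cdot(\nabla H_0(p),1)$, with $|k|\le K$. At any point, the nonconstant part of the Taylor polynomial of $\nu_k/\delta$ has norm at most $CK\sigma/\delta=C/J'$. Composing Taylor polynomials gives
$$\|\chi(\nu_k/\delta)\|_{J'}\le C,\qquad \big\|(1-\chi(\nu_k/\delta))/\nu_k\big\|_{J'}\le C/\delta. \tag{3.2}$$

Let $e$ be the variable conjugate to $t$. We define functions $F_j,Z_j,G_j$ of $(x,p)$ and $s\in[0,1]$, for $1\le j\le J$. Put $Y_1=(1-s)P+Z_1$ and $Y_j=Z_j$ for $j>1$, and let
$$F_1=P,\qquad F_j=-\sum_{i<j}\{Y_i,G_{j-i}\},$$
$$\partial_sZ_{j,k}=\chi(\nu_k/\delta)F_{j,k},\quad Z_j|_{s=0}=0,\qquad G_{j,k}=-\frac{1-\chi(\nu_k/\delta)}{2\pi i\nu_k}F_{j,k}.$$
These functions have degree at most $jK_0\le K$, and
$$\partial_sZ_j+\{H_0+e,G_j\}=F_j.$$

Let $f_j=\sup_s\|F_j\|_{J'-j}$. By (3.1) and (3.2),
$$f_j\le\frac{CKJ'}{\sigma\delta}\sum_{i<j}f_if_{j-i}.$$
Since the Catalan numbers are bounded by powers of $4$,
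$$f_j\le C\epsilon\,q^{j-1},\qquad q=C\epsilon K^2J'^2\delta^{-2}\le\epsilon^{\kappa/2}.$$

Put $Z(s)=\sum Z_j$ and $G=\sum G_j$. The function $Z=Z(1)$ satisfies (2.1). It also satisfies $|Z|\le C\epsilon$ and $|\partial_p^2Z|\le C\epsilon\sigma^{-2}\le C\epsilon^{\kappa/2}$, so it is a normal form.

Let $\Phi_s$ be the flow of $G$ in the time $s$. It preserves $t$, and its action on $(x,p)$ does not depend on $e$. By construction,
$$\frac d{ds}\Big[\big(H_0+e+(1-s)P+Z(s)\big)\circ\Phi_s\Big]=R\circ\Phi_s,\qquad R=\sum_{i,j\le J<i+j}\{Y_i,G_j\},$$
and $\|R\|_r\le CJ^2q^J$. Consequently
$$(H_0+Z+e)\circ\Phi_1=H_*+e,\qquad H_*=H_0+P+\int_0^1R\circ\Phi_s\,ds.$$

In the variables $(Kx,p/\sigma)$, the vector field of $G$ has $C^r$ norm at most $Cq$. Hence $\Phi=\Phi_1$ satisfies (2) and (3). Since $K/\sigma\le\epsilon^{-1}$,
$$\|R\circ\Phi_s\|_{C^r}\le C\epsilon^{-r}J^2q^J.$$
This is $O(\epsilon^{N+1})$ in the smooth case and $O(e^{-K_0})$ in the analytic case, which proves (1). ∎

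## 4 Single resonance

In this section $k$ is primitive, $\vec k\ne0$, and $H=H(\varphi,p)$ is a Tonelli Hamiltonian that depends on $x$ only through $\varphi=k\cdot x$.

### 4.1 Invariant graphs

For a class $c$, put
$$F(\varphi,\lambda)=H(\varphi,c+\lambda\vec k)+\lambda k_0,\qquad E_0(c)=\max_\varphi\min_\lambda F.$$
The set $\{p\in c+\mathbb R\vec k\}$ is invariant, and on it $\dot\varphi=\partial_\lambda F$ and $\dot\lambda=-\partial_\varphi F$. For $E\ge E_0(c)$, the equation $F=E$ has roots $\lambda^-(\varphi)\le\lambda^+(\varphi)$.

A continuous function $\lambda(\varphi)$ of zero mean defines a graph
$$p=c+\lambda(\varphi)\vec k=c+\partial_\theta w,\qquad \partial_tw+H=F(\varphi,\lambda(\varphi)). \tag{4.1}$$

Call $c$ **singular** if $\int\lambda^-\le0\le\int\lambda^+$ at $E=E_0(c)$. In this case a convex combination of $\lambda^\pm$ has zero mean. It satisfies $F\le E_0$ and passes through an equilibrium on that level, so $\alpha(c)=E_0(c)$ by Lemma 2.1.

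Otherwise call $c$ **regular**. Then one of $\lambda^\pm$ has zero mean for a unique $E>E_0(c)$. The corresponding graph is smooth and invariant, and $\alpha(c)=E$.

**Lemma 4.1.**

1. *Every $\omega\notin S_k$ is the frequency $\nabla\alpha(c)$ of a unique class $c=c(\omega)$, which is regular. Its graph $\mathcal T_\omega$ depends continuously on $\omega$. Near $\mathcal T_\omega$ there are exact symplectic action-angle coordinates $(\phi,t,I)$, with $I=c$, in which the Hamiltonian is $\alpha(I)$ and $\partial^2\alpha>0$.*
2. *If $H=H_0+Z$ with $|Z|\le\epsilon_1$, the graphs associated above with $c$ lie in $|p-c|\le C\sqrt{\epsilon_1}$. Every subgradient of $\alpha$ at $c$ is within $C\sqrt{\epsilon_1}$ of $\nabla H_0(c)$. The constant $C$ depends only on $D$.*

*Proof.* Consider $s\mapsto\alpha(c+s\vec k)+sk_0$. It is constant on the interval of singular classes. Outside that interval, it is the inverse of $E\mapsto\int\lambda^\pm$, so its derivative is plus or minus the reciprocal of the period of $\varphi$. The period tends to infinity as $E\downarrow E_0$. Thus the function is $C^1$, and its derivative vanishes exactly at singular classes. Since $\alpha$ is convex and superlinear, every $\omega\notin S_k$ is a subgradient at some class, and this class is regular.

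For regular $c$, the graph $p_c=c+\partial_\theta w_c$ depends smoothly on $c$. The matrix $\partial_cp_c$ is invertible: it is the identity modulo $\vec k$, and $\partial_E\lambda^\pm\ne0$. The generating function $c\cdot\theta+w_c(x)$ now gives the coordinates. Differentiating the Hamilton–Jacobi equation twice in $c$, and averaging over the torus in the variables $(\phi,t)$, gives
$$\partial^2\alpha=\int(\partial_cp_c)^T\,\partial_p^2H\,(\partial_cp_c)>0.$$
This also proves uniqueness.

For (2), the values of $\lambda$ in question lie in an interval containing $0$ on which $H_0(c+\lambda\vec k)+\lambda k_0$ varies by at most $2\epsilon_1$. Uniform convexity gives the first estimate. The second follows from the convexity of $\alpha$ and $|\alpha-H_0|\le\epsilon_1$. ∎

Suppose $k'$ is primitive and $\omega\in S_{k'}\setminus S_k$. The level sets of $k'\cdot(\phi,t)$ in $\mathcal T_\omega$ are connected invariant tori with linear flow. We call them **$k'$-leaves**.

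### 4.2 Leaving a separatrix

Suppose that, on a line $c+\mathbb R\vec k$, the function $\min_\lambda F$ has a unique maximum point, which is nondegenerate. This persists on nearby lines. After a translation of $\theta$, the maximum is at $\varphi=0$. It gives an invariant torus
$$\mathcal T^0=\{k\cdot x=0,\ p=p^0\},$$
with frequency $\omega^0=\partial_pH(0,p^0)\in S_k$. We call $\omega^0$ a **hyperbolic frequency**.

The singular classes on the line form a segment $[c^-,c^+]$. The graphs of $c^\pm$, given by $\lambda^\pm$, are the two separatrices. They intersect exactly in $\mathcal T^0$, and all their orbits have rotation vector $\omega^0$. For an interior class of the segment, the equality set of the graph (4.1) is $\mathcal T^0$.

By the strict convexity of $H(0,\cdot)$, every class $c'$ satisfies
$$\alpha(c')\ge E_0(c')\ge H(0,p^0)+\omega^0\cdot(c'-p^0),$$
and both inequalities are equalities exactly on $[c^-,c^+]$. This has two consequences.

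- As $\omega\to\omega^0$ with $\pm k\cdot(\omega,1)>0$, we have $c(\omega)\to c^\pm$, and $\mathcal T_\omega$ converges uniformly to the corresponding separatrix.
- Distinct nearby lines have distinct hyperbolic frequencies. By invariance of domain, these frequencies fill a neighborhood of $\omega^0$ in $S_k$.

For $k'$ with $\omega^0\in S_{k'}$, define on each separatrix
$$\Delta^\pm(k')=\int_0^1\frac{k'\cdot\dot x}{k\cdot\dot x}\,d\varphi.$$
The next proof shows that the integrand is bounded. The function $\Delta^\pm$ is linear in $k'$, and $\Delta^\pm(k)=1$.

**Lemma 4.2.** *Suppose that $k,k'$ are part of a basis of $\mathbb Z^{n+1}$, that $\omega^0\in S_{k'}$, and that*
$$|\Delta^+(k')|\le1/2. \tag{4.2}$$
*Let $\omega\to\omega^0$ along a segment in $S_{k'}$ on which $k\cdot(\omega,1)>0$. One can choose $k'$-leaves in $\mathcal T_\omega$, depending continuously on $\omega$, whose limit points all satisfy*
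$$|k'\cdot x-\psi(k\cdot x)|\le1/4 \pmod 1. \tag{4.3}$$
*Here $\psi:\mathbb T\to\mathbb R$ is continuous and $\psi(0)=0$. The same statement holds on the negative side.*

*Proof.* For $c=c(\omega)$, let $(\varphi_c,\lambda_c)$ be the hyperbolic equilibrium on the line through $c$. Let $g=k'\cdot\dot x$, regarded as a smooth function of $(\varphi,\lambda,c)$, and let $g_c$ be its value at the equilibrium.

Let $\lambda_{\min}(\varphi)$ be the minimum point of $F(\varphi,\cdot)$. On the upper branch, with $E\ge E_0(c)$,
$$\dot\varphi\ge C^{-1}(\lambda-\lambda_{\min}),\qquad \lambda-\lambda_{\min}\ge C^{-1}\sqrt{E-\min_\lambda F}\ge C^{-1}\mathrm{dist}(\varphi,\varphi_c).$$
It follows that $|g-g_c|\le C\dot\varphi$, uniformly as $\omega\to\omega^0$. By dominated convergence, the functions
$$\Psi_c(\varphi)=\int_{\varphi_c}^{\varphi}\frac{g-g_c}{\dot\varphi}\,d\varphi$$
converge uniformly on bounded intervals, and $\Delta_c=\Psi_c(\varphi_c+1)$ tends to $\Delta^+(k')$. The periodic functions $\psi_c=\Psi_c-\Delta_c(\varphi-\varphi_c)$ therefore converge uniformly to a function $\psi$ with $\psi(0)=0$.

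Let $T_c$ be the period of $\varphi$. Since $\omega\in S_{k'}$, the variable $k'\cdot x$ has zero increment over one period. That is, $g_cT_c+\Delta_c=0$. If $\tau$ is the time elapsed since $\varphi=\varphi_c$, then along a leaf
$$k'\cdot x-\psi_c(\varphi)=\text{const}+\Delta_c\big(\varphi-\varphi_c-\tau/T_c\big).$$
The expression in parentheses is periodic in $\tau$. It is the difference of two increasing functions, each gaining $1$ per period, so its oscillation is at most $1$.

Choose the constant so that the range of the right-hand side is centered at $0$. This choice is continuous in $\omega$ and gives $|k'\cdot x-\psi_c|\le|\Delta_c|/2$. Passing to the limit proves (4.3). For the negative side, replace $k$ by $-k$. ∎

## 5 A path of thin classes

We prove Proposition 2.4. Let $H=H_0+Z$, and let $\Omega'$ be defined like $\Omega$, with $2\delta$ in place of $3\delta$.

Let $\omega\in\Omega'$. By (2.1), on the region $\{|\nabla H_0(p)-\omega|\le\delta\}$ the function $Z$ coincides with its average over a subtorus $\{k\cdot x=0\}$, or over all of $X$. Adding this average to $H_0$ gives a Tonelli Hamiltonian of the kind studied in Section 4.

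By Lemma 4.1(2), and since $\sqrt\epsilon\ll\delta$, the graphs of this Hamiltonian associated with $\omega$ lie in the interior of the region. So the conclusions of Section 4 hold for $H$ over $\Omega'$. In particular, $c(\omega)$ and $\mathcal T_\omega$ are defined off the strong hyperplanes. They do not depend on the average used, because $\mathcal T_\omega$ is the Mather set of frequency $\omega$.

### 5.1 Crossing the strong resonances

Join the $\omega_i$ by a polygonal path in $\Omega$ that crosses the strong hyperplanes transversally. Consider a crossing point $\omega^\flat\in S_k$, with $k$ primitive. The ball of radius $\delta$ about $\omega^\flat$ lies in $\Omega'$ and meets no other strong hyperplane.

On the line $(\nabla H_0)^{-1}(\omega^\flat)+\mathbb R\vec k$, choose a maximum point $\varphi_0$ of $\min_\lambda F$. Add to $Z$ the function
$$-\mu_0\,\chi(p)\big(1-\cos2\pi(k\cdot x-\varphi_0)\big).$$
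Here $\mu_0>0$ is arbitrarily small, and $\chi$ is a cutoff equal to $1$ for $|\nabla H_0(p)-\omega^\flat|\le\delta/2$ and supported where this distance is less than $\delta$.

The new function is still a normal form, and the maximum is now unique and nondegenerate. Thus there is a relatively open set of hyperbolic frequencies in $S_k$ within $C\sqrt\epsilon$ of $\omega^\flat$. We treat the crossings successively, with amplitudes small enough to preserve the earlier nondegeneracy conditions.

For each crossing choose a rational hyperbolic frequency $\omega^0$, using distinct points for distinct crossings. Call it a **gate**. The integer vectors orthogonal to $(\omega^0,1)$ form a lattice of rank $n\ge2$ containing $k$. We may therefore choose $k'$ in this lattice so that $k,k'$ are part of a basis of $\mathbb Z^{n+1}$.

Subtracting suitable multiples of $k$ from $k'$, we obtain vectors $k'_\pm$ with $|\Delta^\pm(k'_\pm)|\le1/2$. Attach to $\omega^0$ a short rational segment in $S_{k'_+}$ on the positive side of $S_k$, and one in $S_{k'_-}$ on the negative side. The two half-balls about $\omega^\flat$ are convex, so the path can be rerouted through these segments.

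The torus $\mathcal T_{\omega_i}$ is minimal and meets $O_i$. Hence, for $\omega$ close to $\omega_i$, every orbit in $\mathcal T_\omega$ meets $O_i$.

Now perturb the remaining vertices to rational points in general position. We obtain a connected finite union $\Gamma\subset\Omega'$ of segments with the following properties.

- Each segment lies in a hyperplane $S_{k'}$, with a specified primitive $k'$.
- $\Gamma$ meets the strong hyperplanes only at gates.
- Segments that meet away from a gate are not parallel. Their common points are rational, and we call them **nodes**.
- $\Gamma$ contains points $\omega_i'$, which are neither gates nor nodes, such that every orbit in $\mathcal T_{\omega_i'}$ meets $O_i$.

### 5.2 Switching resonances

Let $\omega^\times$ be a node. Write $q(\omega^\times,1)=\ell$, with $\ell\in\mathbb Z^{n+1}$ primitive. Choose integer vectors $k_1,k_2$ with $k_1\cdot\ell=1$ and $k_2\cdot\ell=0$, such that $S_{k_2}$ is transversal to all segments through the node.

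Take a small ball about $\omega^\times$ on which $k_1\cdot(\omega,1)\ne0$. We require that its tori lie in one action-angle chart, that it meet only the segments through the node, and that it contain no gate and no $\omega_i'$. Balls about different nodes are taken disjoint. Extend the segments through the node to diameters of the ball.

For large $j$, put
$$k^\pm=\pm k_1+jk_2.$$
The hyperplanes $S_{k^+}$ and $S_{k^-}$ are disjoint inside the ball. They cut each diameter close to the node, on opposite sides of it. Let $D^\pm\subset S_{k^\pm}$ be compact discs inside the ball containing these intersection points.

From every diameter except one, delete the open part between $D^+$ and $D^-$. The union of the remaining segments and the discs is still connected.

Let $\bar H(I)$ be the Hamiltonian in the chart, extended from a neighborhood of the node to a Tonelli function of $I$. Add the functions
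$$-\mu_1\chi^\pm(I)\big(1-\cos2\pi k^\pm\cdot(\phi,t)\big). \tag{5.1}$$
The cutoffs $\chi^\pm\geq0$ equal $1$ near $(\nabla\bar H)^{-1}(D^\pm)$. Their supports are disjoint and correspond to frequencies inside the ball. The amplitude $\mu_1>0$ is arbitrarily small and is chosen after $j$ and the cutoffs.

Near each support, Section 4 applies in the chart with $k=k^\pm$. Every $\omega^0\in D^\pm$ is a hyperbolic frequency, and its segment of singular classes contains $I^0=(\nabla\bar H)^{-1}(\omega^0)$.

We check the hypotheses of Lemma 4.2 at a point where a diameter contained in $S_{k'}$ meets $D^\pm$. Since $k\cdot\ell=\pm1$ and $k'\cdot\ell=0$, the vectors $k,k'$ are part of a basis. On a separatrix, $I=I^0+\lambda\vec k$, so
$$\left|\frac{k'\cdot(\nabla\bar H(I),1)}{k\cdot(\nabla\bar H(I),1)}\right|
=\left|\frac{\vec k'\cdot\bar A\vec k}{\vec k\cdot\bar A\vec k}\right|\le C\frac{|\vec k'|}{|\vec k|},$$
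where $\bar A$ is the average of $\partial^2\bar H$ on $[I^0,I]$. Thus (4.2) holds on both sides when $j$ is large.

We must also check that the graphs constructed in the chart are graphs in the original coordinates. By Lemma 4.1(2), their oscillation in $I$ is $O(\sqrt{\mu_1})$. For frequencies near $D^\pm$ the cutoff equals $1$ on them, and
$$|\partial_\varphi F|\le C\mu_1|\sin2\pi\varphi|,\qquad |\partial_\lambda F|\ge C^{-1}\sqrt{\mu_1(1-\cos2\pi\varphi)}$$
on both branches. Hence $\lambda^\pm$ and their convex combinations have Lipschitz constant $O(\sqrt{\mu_1})$. For the other frequencies on the diameters, $|\partial_\lambda F|$ is bounded below, and the Lipschitz constant is $O(\mu_1)$.

The chart sends the tori $I=\text{const}$ to graphs and is exact symplectic in the extended phase space. For small $\mu_1$, it therefore sends these Lipschitz graphs to Lipschitz graphs of closed forms of the same class. The inequality in Lemma 2.1 and its equality set are preserved. The two projections of such a graph to $X$ differ by a homeomorphism, so thinness can be checked in the chart.

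### 5.3 Selecting the Mañé sets

Let $H'$ be the Hamiltonian obtained after adding (5.1) at all nodes. From now on $c(\omega)$ and $\mathcal T_\omega$ refer to $H'$.

Call **junctions** the gates and the points where the remaining segments meet the discs. The junctions cut these segments into pieces that are otherwise disjoint. At most one piece arrives at a junction from each side of its hyperplane.

Let $\mathcal C$ be the union of:

- the classes $c(\omega)$ along the pieces;
- the segments $[c^-,c^+]$ at the junctions;
- the sets $(\nabla\bar H)^{-1}(D^\pm)$.

By §4.2, the set $\mathcal C$ is connected. It contains the classes $c_i=c(\omega_i')$.

Along each piece choose leaves $\Lambda_\omega\subset\mathcal T_\omega$ continuously. Near a junction use the leaves given by Lemma 4.2. The choices at the two ends of a piece can be interpolated, since the leaves of each torus form a circle.

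At a junction $\omega^0$, let $\Lambda_{\omega^0}$ be the union of the limit points of these leaves and the band
$$\Sigma=\{k\cdot x=0,\ |k'\cdot x|\le1/4,\ p=p^0\}\subset\mathcal T^0,$$
written in the coordinates of §4.2. The band is the same for both sides of a gate, because $k'_+-k'_-$ is a multiple of $k$. It is invariant, and it is connected because $k,k'$ are part of a basis. By (4.3), $\Lambda_{\omega^0}\cap\mathcal T^0=\Sigma$.

The set $\Lambda=\bigcup\Lambda_\omega$ is compact. Choose a smooth compactly supported function $Q_0\ge0$ whose zero set, in a region containing all the graphs under consideration, is exactly $\Lambda$. Put
$$H''=H'-\mu_2Q_0,$$
with $\mu_2>0$ small. The vector fields of $H'$ and $H''$ agree on $\Lambda$.

Each graph still satisfies the inequality of Lemma 2.1. Its new equality set $Y$ is the intersection of the old one with $\Lambda$. The $H'$-orbit of a point of $\Lambda_\omega$ has rotation vector $\omega$, so only one of the sets $\Lambda_\omega$ contributes to this intersection. There are three cases.

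1. For $c=c(\omega)$ on a piece, $Y=Y_0=\Lambda_\omega$. The map $k'\cdot(\phi,t)$ is constant on $Y$.
2. For $c$ in the interior of $[c^-,c^+]$ at a junction, $Y=Y_0=\Sigma$. The map $k\cdot x$ is constant on $Y$.
3. For $c=c^\pm$, the set $Y$ lies in a separatrix, so $Y_0=\Sigma$. If a piece arrives from this side, then $k'\cdot x-\psi(k\cdot x)$ omits the value $1/2$ on $Y$, by (4.3). Otherwise $Y=\Sigma$.

In each case Lemma 2.1 shows that $c$ is thin for $H''$.

It remains to consider $c\in(\nabla\bar H)^{-1}(D^\pm)$. Apply Lemma 2.1 to $H'$ and the graph $I=c$. Its equality set is the torus $k^\pm\cdot(\phi,t)=0$, so $c$ is thin for $H'$. These classes form a compact set, and they remain thin for $H''$ when $\mu_2$ is small.

Thus all of $\mathcal C$ is thin. Moreover $\widetilde{\mathcal N}(c_i)\subset\Lambda_{\omega_i'}$, and the flow on this leaf was not changed in §§5.2–5.3. Every orbit in it therefore meets $O_i$. All the perturbations were compactly supported and arbitrarily small, which proves Proposition 2.4. ∎

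## 6 The Arnold mechanism for thin classes

We prove Proposition 2.2. The Lagrangian of $H-V$ is $L+V$.

Suppose $c$ and $c'$ each have a unique minimizing measure. Let $\mathcal G(c)$ be the union, in phase space, of the backward rays of the weak KAM solution of class $c$. We say that $c$ **leads to** $c'$ if every closed forward invariant set containing $\mathcal G(c)$ also contains $\mathcal G(c')$.

We will show that, for a random potential, a step of size $\eta$ fails with probability $O(\eta^2)$.

### 6.1 Crossings

Fix a thin class $c_*$. Smoothing the map in the definition and collapsing an arc of $\mathbb T$, we obtain a smooth map $f:X\to\mathbb T$, not homotopic to a constant, such that
$$W=f^{-1}(0)$$
contains $\mathcal N(c_*)$ in its interior. For a curve with ends in $W$, the number $\int df$ is an integer. If it is nonzero, the curve meets $\{f=1/2\}$.

**Lemma 6.1.** *There are $b\in(0,1)$, $T_0\ge1$, and a neighborhood of $(0,c_*)$ in $C^2(X)\times\mathbb R^n$, such that the following holds for $(V,c)$ in this neighborhood. If a curve on $[t-T_0,t+T_0]$ has defect at most $b$ for some dominated function, then $\gamma(t)\in\operatorname{int}W$.*

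*Proof.* Otherwise there are $(V_j,c_j)\to(0,c_*)$ and curves on intervals of length $2j$, with defects at most $1/j$, whose midpoints lie outside $\operatorname{int}W$. Every segment of the $j$-th curve realizes the corresponding potential $\Pi_{c_j}$ within $1/j$. After integer time shifts, a subsequence converges locally uniformly. By lower semicontinuity of the action and continuity of $\alpha$, every segment of the limit realizes $\Pi_{c_*}$. The limit thus lies in $\mathcal N(c_*)$ and contains a point outside $\operatorname{int}W$, a contradiction. ∎

In particular, all the nearby Mather sets project into $\operatorname{int}W$. In what follows, $(V,c)$ and $(V,c')$ belong to this neighborhood, $|c-c'|\le\eta$, and $\eta$ is small. Constants are independent of $V,c,c',\eta$.

Let $u$ be a backward solution for $c$, and $u'$ a forward solution for $c'$. Given $T\ge2$, a **crossing with center $\tau$** is a curve on $[\tau-T,\tau+T]$ such that
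$$\gamma(t)\in W\ \text{ for }|t-\tau|\ge T/2,\qquad \gamma(\tau)\notin\operatorname{int}W,\qquad \int_\gamma df\ne0.$$
Define
$$\mathcal J(\gamma)=u(\gamma(\tau-T))+A_c(\gamma)-u'(\gamma(\tau+T)),$$
and let $M$ be its minimum over all crossings. The constraints are closed under uniform convergence, so the minimum is attained.

**Lemma 6.2.** *One can fix $T$ and $C_0$ so that every crossing with $\mathcal J(\gamma)\le M+b/10$ has the following properties.*

1. *$\int|\dot\gamma|^2\le C_0$ on every unit interval.*
2. *$\gamma(t)\in\operatorname{int}W$ for $|t-\tau|\ge T/2$.*
3. *The defect $d_u$ on the first $T_0$ units of time, and the defect $d_{u'}$ on the last $T_0$ units, are at most $b/4$.*
4. *There is a crossing $\gamma'$, with center $\tau'$, such that $f(\gamma'(\tau'))=1/2$ and $\mathcal J(\gamma')\le\mathcal J(\gamma)+C_0\eta$.*

*Proof.* The class of $df$ has a nonzero spatial part. Indeed, it is nonzero, and $df$ vanishes along the orbits of the Mather set. Take such an orbit, and insert during one unit of time an extra turn around a cycle of $\mathbb T^n$ on which $df$ has nonzero integral. This gives a crossing whose defect $d_u$ is bounded independently of $T$.

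We have $\mathcal J=d_u+(u-u')(\text{end})$, and the oscillations of $u,u'$ are bounded. Hence $d_u(\gamma)$ is bounded independently of $T$, which gives (1). It follows that $A_c$ and $A_{c'}$ differ by at most $C\eta T$ on any segment of $\gamma$. For $\eta T\le1$ we obtain
$$d_u(\gamma)+d_{u'}(\gamma)\le C_*,$$
with $C_*$ independent of $T$.

Call $t$ *quiet* if $d_u+d_{u'}\le b/2$ on $[t-T_0,t+T_0]$. At a quiet time the curve is in $W$. Every interval of length $T_1=2T_0(2C_*/b+2)$ contains a quiet time together with its window. Fix $T=4T_1$.

Divide the domain into eight intervals of length $T_1$, and choose a quiet time in each. Between some consecutive pair $t_1<t_2$ of these times, $\int df\ne0$. We have $t_2-t_1\le T/2$. Choose $\tau'\in(t_1,t_2)$ with $f(\gamma(\tau'))=1/2$.

Replace $\gamma$ before $t_1$ by a backward ray of $u$, and after $t_2$ by a forward ray of $u'$. Since $t_1$ and $t_2$ are quiet, Lemma 6.1 shows that both rays stay in $W$. The restriction $\gamma'$ of the new curve to $[\tau'-T,\tau'+T]$ is therefore a crossing, and
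$$M\le\mathcal J(\gamma')\le\mathcal J(\gamma)-d_u(\gamma|_{t\le t_1})-d_{u'}(\gamma|_{t\ge t_2})+C\eta T.$$
This proves (4). It also shows that the two displayed defects are at most $b/4$, which proves (3).

Finally, extend $\gamma$ by rays at its two ends. Lemma 6.1 shows that $\gamma(t)\in\operatorname{int}W$ for $t\notin(t_1,t_2)$. In particular $\tau\in(t_1,t_2)$, and (2) follows. ∎

### 6.2 One step

Apply Lemma 6.2(4) to a minimizer. We obtain a crossing $\gamma_0$, with center $\tau$, such that
$$f(\gamma_0(\tau))=1/2,\qquad \mathcal J(\gamma_0)\le M+C_0\eta.$$
Fix $\varrho_0<1/4$ smaller than half the distance from $W$ to $\{f=1/2\}$.

**Lemma 6.3.** *There is $C_1\ge C_0$ with the following property. Suppose that $c,c'$ have unique minimizing measures. Suppose also that, for some $\varrho\in(0,\varrho_0)$, every crossing with center $\tau$ and $|\gamma(\tau)-\gamma_0(\tau)|=\varrho$ satisfies $\mathcal J(\gamma)>M+C_1\eta$. Then $c$ leads to $c'$.*

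*Proof.* Consider the crossings with center $\tau$ and $|\gamma(\tau)-\gamma_0(\tau)|\le\varrho$. Lift them to $\mathbb R^n$ so that their values at time $\tau$ lie in one lift of this ball. Put
$$\mathcal J'(\gamma)=\mathcal J(\gamma)+(c-c')\cdot\big(\tilde\gamma(\tau+T)-\tilde\gamma_0(\tau)\big),$$
and let $M'$ be its minimum.

The action is quadratically coercive, so curves with $\mathcal J'\le M+1$ have bounded displacement. For a suitable $C_1$, independent of $\varrho$, the inequality $\mathcal J'\le M'+\eta$ therefore implies $\mathcal J\le M+C_1\eta$. By the hypothesis and Lemma 6.2(2), such a curve satisfies all the constraints strictly. Every uniformly close curve is then also admissible.

Normalize $u'$ as in (W4), and let $v$ be the corresponding backward solution for $c'$. For $y\in X$ and large $S$ compatible with the time coordinate of $y$, minimize
$$\mathcal J'(\gamma)+u'(\gamma(\tau+T))+A_{c'}(\xi), \tag{6.1}$$
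where $\xi$ is a curve of duration $S$ from $\gamma(\tau+T)$ to $y$. Let $w_S(y)$ be the minimum. By (W4),
$$\liminf_{S\to\infty}w_S(y)=M'+v(y),\qquad w_S(y)\ge M'+v(y)-o(1), \tag{6.2}$$
where the error is uniform over $y$ in a given time section.

Take $S_j\to\infty$ realizing the lower limit, and minimizers $(\gamma_j,\xi_j)$. Then $\mathcal J'(\gamma_j)\to M'$, so the constraints are inactive for large $j$. Up to a constant, (6.1) equals
$$u(\text{start})+c\cdot\tilde\gamma(\tau-T)+\int (L+V)\,dt-c'\cdot\tilde\xi(\text{end}),$$
where the integral is taken over both curves.

Precede $\gamma_j$ by a backward ray of $u$. Since $u$ is dominated, the concatenation of this ray with $\gamma_j$ and $\xi_j$ minimizes the action locally, including at the two joining times. It is therefore an orbit whose past lies in $\mathcal G(c)$.

Let $\mathcal F\supset\mathcal G(c)$ be closed and forward invariant. The whole orbit lies in $\mathcal F$. By (6.2), the defect $d_v$ of any final segment of $\xi_j$ of fixed length tends to zero. A subsequence thus converges to a backward ray of $v$ that ends at $y$ and lies in $\mathcal F$.

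If $y$ is an interior point of a given ray of $v$, the ray ending at $y$ is unique by (W1). Hence $\mathcal G(c')\subset\mathcal F$. ∎

Suppose now that the second hypothesis of Lemma 6.3 fails for every $\varrho$. Then there are crossings with $\mathcal J\le M+C_1\eta$ passing at every distance $\varrho\in(0,\varrho_0)$ from $\gamma_0(\tau)$. We distinguish three of them by their integrals against bump functions.

For small $\varsigma>0$, choose finitely many smooth functions $V_i:X\to[0,1]$, with supports disjoint from $W$ and of diameter at most $\varsigma$. We require that each point within $\varrho_0$ of $\{f=1/2\}$ have some $V_i$ equal to $1$ on its $\varsigma/10$-neighborhood.

By Lemma 6.2(1), the crossings in question are uniformly $1/2$-Hölder. Suppose one of them meets a support containing a point $(\theta,\tau)$. Then $\theta$ is within $C\sqrt\varsigma$ of one of its positions at the times $\tau+\mathbb Z$, or of one of its ends. There are at most $2T+3$ such points. Fix $\varsigma$ so small that two crossings exclude in this way a set of radii of measure less than $\varrho_0$.

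We can then choose successively crossings $\gamma_1,\gamma_2$ and indices $i_1\ne i_2$ such that the vectors
$$\nu(\gamma)=\Big(\int_\gamma V_{i_1}\,dt,\ \int_\gamma V_{i_2}\,dt\Big)\in[0,2T]^2$$
satisfy
$$\nu(\gamma_0)=(0,0),\qquad \nu(\gamma_1)\in[b_1,2T]\times\{0\},\qquad \nu(\gamma_2)\in[0,2T]\times[b_1,2T].$$
Here $b_1>0$ is a constant determined by $\varsigma$ and the Hölder bound. The triangle with these vertices contains a disc of fixed radius $b_2>0$, whose center $g$ belongs to a fixed finite subset of $\mathbb R^2$.

### 6.3 Random potentials

The set of thin classes is open, so we can join $c_1,\dots,c_l$, in order, by a polygonal path inside it. Cover this path by finitely many of the neighborhoods considered in §6.1.

Let $(V_i)_{i\ge1}$ be a sequence of smooth functions that has dense span in $C^0(X)$ and contains all the associated bump functions. Put
$$V_s=\sum_i s_iV_i,$$
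where the $s_i$ are independent and uniformly distributed in $[0,\bar s_i]$. Choose $\bar s_i>0$ so that the series converges uniformly in every $C^j$ norm and is as small as required in $C^r$.

For fixed $c$, the value $\alpha(c)$ is a convex function of each $s_i$. Almost surely it is differentiable in every $s_i$. All minimizing measures then give the same integral to every $V_i$, and so they coincide by (W2). Thus each fixed class has a unique minimizing measure almost surely.

**Lemma 6.4.** *If $c,c'$ lie in one of the chosen neighborhoods and $|c-c'|\le\eta$, then $c$ leads to $c'$ outside a set of probability $C\eta^2$.*

*Proof.* Fix $i_1,i_2,g$. Let $\mathcal B$ be the set of parameters $s$ for which, for some solutions $u,u'$, there are three crossings with $\mathcal J\le M+C_1\eta$ whose vectors $\nu$ span a triangle containing the disc of radius $b_2$ about $g$. By compactness of the solutions and of these crossings, $\mathcal B$ is closed. By §6.2, it suffices to show that each of the finitely many sets $\mathcal B$ has probability $O(\eta^2)$.

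Fix all coordinates except $s_{i_1},s_{i_2}$. On this slice the potential does not change in $W$, which contains the projected Mather sets. So $\alpha(c)$, $\alpha(c')$ and the minimizing measures are constant on the slice. For almost every slice these measures are unique. On such a slice fix $\zeta\in\mathcal M(c)$ and $\zeta'\in\mathcal M(c')$, and take
$$u_s=\Pi_{c}(\zeta,\cdot),\qquad u'_s=-\Pi_{c'}(\cdot,\zeta'),$$
computed for $L+V_s$. Let $M(s)$ be the corresponding minimum.

Let $\gamma$ be a crossing with $\mathcal J_s(\gamma)\le M(s)+C_1\eta$. Take an almost optimal curve from $\zeta$ to the start of $\gamma$. Extend it backward by the orbit of $\zeta$ and forward by $\gamma$. By Lemmas 6.2(3) and 6.1, the almost optimal curve stays in $W$. Its action is therefore the same for every $s'$ in the slice, and $u_{s'}\le u_s$ at the start of $\gamma$. Similarly, $-u'_{s'}\le-u'_s$ at its end.

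The set of crossings does not depend on the parameter. Hence
$$M(s')\le M(s)+C_1\eta+\nu(\gamma)\cdot(s'-s).$$
For $s\in\mathcal B$, convex combinations of three such inequalities give
$$M(s')\le M(s)+C_1\eta+g\cdot(s'-s)-b_2|s'-s|.$$
If also $s'\in\mathcal B$, interchange $s$ and $s'$ and add. We obtain $|s'-s|\le C_1\eta/b_2$. So the slice of $\mathcal B$ has area $O(\eta^2)$, and Fubini's theorem finishes the proof. ∎

*Proof of Proposition 2.2.* Subdivide the polygonal path into $O(1/\eta)$ steps of size at most $\eta$, including the $c_i$ among the subdivision points. By Lemma 6.4, the probability that some step fails is $O(\eta)$. For small $\eta$ we can therefore choose $V=V_s$ so that $c_i$ leads to $c_{i+1}$ for all $i$.

Every orbit in the original set $\widetilde{\mathcal N}(c_i)$ meets $O_i$. By compactness, this holds within a bounded time for all nearby orbits of nearby Hamiltonians. By (W1) and (W2), if the $\bar s_i$ are small enough, every ray in $\mathcal G(c_i)$ meets $O_i$ at arbitrarily early times.

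Let $\mathcal F_0$ be the whole phase space. For $i\ge1$, let $\mathcal F_i$ be the closure of the set of points whose past orbit has visited $O_1,\dots,O_i$ in order. These sets are closed and forward invariant.

Suppose $\mathcal G(c_i)\subset\mathcal F_{i-1}$. Every point of $\mathcal G(c_i)$ is a forward image of a point of $O_i\cap\mathcal F_{i-1}$, and $O_i$ is open. Hence $\mathcal G(c_i)\subset\mathcal F_i$. If $i<l$, it follows that $\mathcal G(c_{i+1})\subset\mathcal F_i$. By induction $\mathcal F_l$ is nonempty, which gives the required orbit. ∎
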